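\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\PP{\mathbb P}
\def\SL{\mathrm{SL}}
\def\Gr{\mathbf G}
\def\La{\mathcal L}
\def\X{\mathcal X}
\def\va{\mathbf a}
\def\vb{\mathbf b}
\def\vt{\mathbf t}
\def\vx{\mathbf x}
\def\eps{\varepsilon}
\def\la{\lambda}
\def\sys{\operatorname{sys}}
\def\le{\leqslant}
\def\ge{\geqslant}

\title{On Korobov's bound with restricted numerators\\ and in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
Annotation.
\end{center}

{\it\small
Let $q$ be any sufficiently large integer. We show that the ratio set of two arbitrary sets of invertible residues, each of density at least $2^{-\sqrt{\log q/\log\log q}}$, contains a numerator $a$ for which the partial quotients of $a/q$ are $O(\sqrt{\log q\log\log q})$.
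We obtain the same saving over Korobov's bound in every dimension $d$: there is a lattice rule with exactly $q$ nodes and Zaremba index $\gg q(\log q)^{3/2-d}(\log\log q)^{-1/2}$.
}

\section{Introduction}

A reduced fraction from $(0,1)$ has a unique expansion $a/q=[0;c_1,\dots,c_s]$ with $c_s\ge2$. Put $\mathcal M(a)=\max_j c_j$, and regard $a$ as an element of the group $\Z_q^*$ of units of $\Z_q=\Z/q\Z$. Zaremba \cite{Z72} conjectured that $\min_a\mathcal M(a)\le5$ for every $q$.

This is the two--dimensional case of a problem of numerical integration. For $\va\in\Z_q^d$ and $\vx\in\Z^d$ write
\[
\La(\va)=\{\vx\in\Z^d:\ \va\cdot\vx\equiv0\pmod q\}\,,\qquad H(\vx)=\prod_{i=1}^d\max\{1,|x_i|\}\,,
\]
\[
\rho(\va)=\min_{0\ne\vx\in\La(\va)}H(\vx)\,,\qquad P_\alpha(\va)=\sum_{0\ne\vx\in\La(\va)}H(\vx)^{-\alpha}\quad(\alpha>1)\,.
\]
The number $\rho(\va)$ is the Zaremba index. The number $P_\alpha(\va)$ is the worst error of the quadrature with nodes $j\va/q$ on periodic functions whose Fourier coefficients are bounded by $H^{-\alpha}$. The averaging arguments of Korobov, Bakhvalov, Hlawka and Zaremba give vectors with
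\begin{equation}\label{f:classical}
\rho(\va)\gg\frac{q}{(\log q)^{d-1}}\,,\qquad P_\alpha(\va)\ll\frac{(\log q)^{\alpha(d-1)}}{q^\alpha}\,,
\end{equation}
see \cite{Bakh}, \cite{Kor}, \cite[Chapter 5]{Nied} and \cite[Section 4.2]{DPSUY}. For $d=2$ the first inequality amounts to $\min_a\mathcal M(a)\ll\log q$.

Moshchevitin, Murphy and Shkredov \cite{MMS} lowered the last bound to $O(\log q/\log\log q)$ for square--free $q$, for prime powers and for $q$ without small prime factors. In recent preprints Shkredov \cite{Sh} announced an absolute bound for the same denominators, and Zhang \cite{Zh} announced it for all denominators. These works treat an unrestricted numerator in dimension two. For numerators from a coset of a subgroup of $\Z_p^*$ of size $p^{7/8+\eps}$, Moshchevitin and Ushanov \cite{MU} obtained the bound $O(\log p)$. For $d\ge3$ and a prescribed modulus we know of no published improvement of the orders of magnitude in \eqref{f:classical}.

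Our result strengthens the main theorem of \cite{MMS} in both of these directions at once.

\begin{theorem}\label{t:main}
For any $d\ge2$ and $\alpha>1$ there is $C>0$ with the following property. Let $q$ be a sufficiently large integer, let
\[
\sqrt{\log q/\log\log q}\le K\le(\log q)^{0.99}\,,\qquad M=CK\log\log q\,,
\]
and let $A,B\subseteq\Z_q^*$ be any sets with $|A|,|B|\ge2^{-K}\varphi(q)$. Then a proportion at least $q^{-1/(K\log\log q)}$ of the vectors $\va\in A\times B\times(\Z_q^*)^{d-2}$ satisfy
\begin{equation}\label{f:main}
\mathcal M(a_1a_2^{-1})\le M\,,\qquad \rho(\va)\ge\frac{q}{M(\log q)^{d-2}}\,,
\end{equation}
\begin{equation}\label{f:main_P}
P_\alpha(\va)\ll\frac{(\log q)^{\alpha(d-1)}}{q^\alpha}\left(\frac{M}{\log q}\right)^{\alpha-1}.
\end{equation}
In particular, for every $d\ge2$ and every large $q$ there is $\va\in(\Z_q^*)^d$ with
\begin{equation}\label{f:index}
\rho(\va)\gg\frac{q}{(\log q)^{d-3/2}(\log\log q)^{1/2}}\,.
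\end{equation}
\end{theorem}

\begin{corollary}\label{c:main}
Let $q$ be sufficiently large.

\noindent{\rm(a)} Any coset of a subgroup of $\Z_q^*$ of index at most $2^{\sqrt{\log q/\log\log q}}$ contains an element $a$ with $\mathcal M(a)\ll\sqrt{\log q\log\log q}$.

\noindent{\rm(b)} Let $2\le s\le(\log q)^{0.9}$. Any subset of $\Z_q^*$ of density at least $2^{-\sqrt{s\log q/\log\log q}}$ contains $a_1,\dots,a_s$ with $\mathcal M(a_ia_j^{-1})\ll\sqrt{s\log q\log\log q}$ for all $i\ne j$.
\end{corollary}

In the special case $d=2$, $A=B=\Z_q^*$, the bounds announced in \cite{Sh}, \cite{Zh} are stronger than ours, and we do not use them. The multidimensional analogue of Zaremba's conjecture would have the exponent $d-2$ in \eqref{f:index}. We do not prove this, but cover half of the distance to it from \eqref{f:classical}. For square--free $q$ all the results we quote are published. For the remaining $q$ we need the flattening theorem from the preprint \cite{Zh}, stated below as Theorem \ref{t:flat}.

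From \cite{MMS} we take the idea of cutting the conditions into two halves, each almost invariant under a unipotent matrix, and joining the halves by expansion in $\SL_2(\Z_q)$. This leaves a strip of conditions in the middle which have no such invariance. Our main new tool, Proposition \ref{p:tri}, says that each of them is almost independent of both halves taken together. Its proof uses dilations by the divisors of a highly composite number. It is motivated by the principle that pairwise independence forces joint independence in sufficiently rigid dynamical systems, see \cite{dJR}, \cite{EL}.

Section \ref{s:bi} contains the expansion estimate and Section \ref{s:tri} contains Proposition \ref{p:tri}. In Section \ref{s:end} we construct the two halves and deduce Theorem \ref{t:main}. The appendix gives a large deviation inequality needed in Section \ref{s:tri}.

Logarithms are binary, $n=\log q$, and $q$ is always large. The positive constants $c,C$ may change from line to line. They, and the constants implied by $\ll$ and $O$, depend only on $d$ and $\alpha$. We often use the bound $q/\varphi(q)\ll\log n$.

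\section{The bilinear case}\label{s:bi}

Put $u=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $v=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$. Given positive integers $Q,N$ and a unitary representation of a group containing $u^Q$ and $v^Q$, consider the operators
\begin{equation}\label{def:UV}
U=\frac1N\sum_{j=1}^Nu^{Qj}\,,\qquad V=\frac1N\sum_{j=1}^Nv^{Qj}\,.
\end{equation}
The {\it level} of an irreducible representation of $\SL_2(\Z_q)$ is the least $h\mid q$ such that it factors through $\SL_2(\Z_h)$. It is well known that such a representation has dimension at least $h^{1-o(1)}$. Indeed, $u$ has an eigenvalue of order $h$ in it, and $u$ is conjugate to $u^{\la^2}$ for all $\la\in\Z_h^*$.

The next result is due to Bourgain, Gamburd and Sarnak \cite[Section 4]{BGS} for square--free $h$ and to Zhang \cite[Section 2]{Zh} in general. The norms in it refer to the counting measure.

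\begin{theorem}\label{t:flat}
For any $\kappa_0>0$ there are $\omega_0,\eta_0>0$ such that the following holds for large $h$. Let $\nu$ be a symmetric probability measure on $\SL_2(\Z_h)$ with $\|\nu\|_2>h^{-5/4}$. Suppose that
\begin{equation}\label{f:nonconc}
\nu\{x:\ \mathrm{Tr}(Tx)\equiv t\pmod{h_1}\}<h_1^{-\kappa_0}
\end{equation}
for all $t$, all divisors $h_1>h^{\omega_0}$ of $h$, and all matrices $T$ which vanish modulo no prime factor of $h$. Then $\|\nu*\nu\|_2<h^{-\eta_0}\|\nu\|_2$.
\end{theorem}

We need a version of \cite[Lemma 4]{MMS} in which $N$ may be $q^{o(1)}$ and the step $Q$ may grow. For $N\ge q^\eps$ compare \cite{KL}, \cite{Zh}. The proof follows the scheme of \cite{BG}, \cite{BGS}.

\begin{lemma}\label{l:exp}
There is an absolute $\kappa\in(0,1)$ such that, in any irreducible representation of level $h$, one has $\|UV\|\ll\min\{h,N\}^{-\kappa}$ provided $Q\le\min\{h,N\}^\kappa$.
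\end{lemma}

\begin{proof}
Let $c_0$ be a small absolute constant, let $N_1=\lfloor\min\{h,N\}^{c_0}\rfloor$, and let $U_1,V_1$ be the averages with parameters $2Q,N_1$. Then $UV=UU_1V_1V+O(N_1/N)$. So it suffices to prove $\|UV\|\le N^{-c}$ when $N$ is large and $2\le Q\le N\le h^{c_0}$.

Now $u^Q,v^Q$ freely generate a group $\Gamma\subset\SL_2(\Z)$. Let $\mu$ be the probability measure on $\Gamma$ which acts as $U^*UVV^*$. In $\ell^2(\Gamma)$ let $\Pi$ be the projection onto the reduced words beginning with a nonzero power of $v^Q$. Disjointness of translates gives $\|U\Pi\|,\|V^*(1-\Pi)\|\le N^{-1/2}$. Hence $\|UV\|\le2N^{-1/2}$ in $\ell^2(\Gamma)$.

Let $\beta_s(k)$ be the largest $\mu^{*k}$--measure of an affine subspace of $\mathrm{Mat}_2(\mathbb C)$ of dimension at most $s$. We have just shown that $\beta_0(k)\le N^{-k/3}$. Take an affine subspace $W$ of dimension $s\in\{1,2,3\}$ which meets $\Gamma$. The set $\{y:yW\subseteq W\}$ has the form $1+\mathfrak a$, where $\mathfrak a$ is a proper linear subspace closed under multiplication. By Burnside's theorem $\mathfrak a$ has a common eigenvector. So the stabilizer of $W$ in $\Gamma$ is solvable, hence cyclic, and it has at most $9kN$ elements of word length at most $4kN$. For independent $x,x',y$ with law $\mu^{*k}$ the Cauchy--Schwarz inequality gives
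\[
\PP(xy\in W)^2\le\PP(y\in x^{-1}W\cap x'^{-1}W)\le\beta_{s-1}(k)+9kN\beta_0(k)\,.
\]
Applying this three times, we get $\beta_3(8k)\le N^{-ck}$ for all $k$ larger than an absolute constant $k_0$.

Let $h_1$ and $T$ be as in \eqref{f:nonconc}, and put $k=\lfloor c\log h_1/\log N\rfloor$ with a small $c$. Suppose that five matrices $x_0,\dots,x_4$ from the support of $\mu^{*8k}$ satisfy the congruence in \eqref{f:nonconc}. The determinant of the four vectors $x_i-x_0$ annihilates $T$ modulo $h_1$, so it is divisible by $h_1$. Its size is $N^{O(k)}<h_1$, so it vanishes. Thus all solutions lie in one hyperplane. If $k\ge k_0$, this proves \eqref{f:nonconc} for $\mu^{*8k}$ with an absolute $\kappa_0$. This $\kappa_0$ determines $\omega_0$, and we choose $c_0$ so small that $k\ge k_0$ whenever $h_1>h^{\omega_0}$.

Property \eqref{f:nonconc} survives convolution with any probability measure. Put $l=\lceil\log h/\log N\rceil$ and let $\nu$ be the convolution of $\mu^{*l}$ with its reflection. By Theorem \ref{t:flat} we have $\|\nu^{*j}\|_2\le h^{-5/4}$ for some $j=O(1)$. By the Plancherel formula and the bound for the dimension, $\nu^{*j}$ acts in our representation with norm at most $h^{-1/5}$. The spectral radius of $U^*UVV^*$ equals $\|UV\|^2$. Therefore $\|UV\|^{4lj}\le h^{-1/5}$, which gives $\|UV\|\le N^{-c}$.
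\end{proof}

The group $\SL_2(\Z_q)$ acts transitively on
\[
Y_2=\{(a_1,a_2)\in\Z_q^2:\ \gcd(a_1,a_2,q)=1\}\,,\qquad|Y_2|\ge q^2/2\,.
\]
Here $u(a_1,a_2)=(a_1+a_2,a_2)$ and $v(a_1,a_2)=(a_1,a_1+a_2)$. From now on all finite sets carry the uniform probability measure. We call a function $F$ on $Y_2$ {\it $(g,N')$--smooth} if $\PP(F\circ g\ne F)\le1/N'$. If $F$ is $(u^Q,N')$--smooth and takes values in the unit ball of a Hilbert space, then
\begin{equation}\label{f:smooth}
\|UF-F\|_2\,,\ \|U^*F-F\|_2\le2\sqrt{N/N'}\,,
\end{equation}
and similarly for $v$.

\begin{corollary}\label{c:bi}
Let $f_1$ be $(u,N')$--smooth, let $f_2$ be $(v,N')$--smooth, and let $\bar f_1,\bar f_2$ be their averages over the orbits of $u$ and $v$, respectively. Then
\[
\E f_1f_2=\E\bar f_1\bar f_2+O\big(N'^{-c}\|f_1\|_\infty\|f_2\|_\infty\big)\,.
\]
\end{corollary}

\begin{proof}
Take $Q=1$ and $N=\lfloor\sqrt{N'}\rfloor$, and let $\bar U,\bar V$ be the averages over full orbits. By \eqref{f:smooth} it is enough to show that $\|UV-\bar U\bar V\|\ll N^{-c}$ in each irreducible representation. If the level is at most $\sqrt N$, then $U-\bar U$ and $V-\bar V$ are $O(N^{-1/2})$. Otherwise we apply Lemma \ref{l:exp} and the identity $\bar U\bar V=\bar UUV\bar V$.
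\end{proof}

\section{The trilinear case}\label{s:tri}

Let $Y=Y_2\times\Z_q^{d-2}$, and write its points as $\va=(a_1,a_2,\vb)$. The group $\SL_2(\Z_q)$ acts on the first two coordinates. A function on $Y$ is called smooth if it is smooth for each fixed $\vb$. For $\vt\in\Z_{\ge0}^d$ put
\[
X_i=2^{t_i}\,,\qquad\sigma_\vt=X_1\cdots X_d/q\,,\qquad\tau=\tau(\vt)=t_2-t_1\,.
\]
Let $\mathcal T=\{\vt:n^{-d}\le\sigma_\vt\le1\}$. Let $E_\vt$ be the set of $\va\in Y$ for which $\La(\va)$ contains a vector with
\begin{equation}\label{def:E}
X_i\le|x_i|<2X_i\quad(i=1,2)\,,\qquad|x_i|<2X_i\quad(i\ge3)\,.
\end{equation}

\begin{proposition}\label{p:tri}
There is an integer $C_0=C_0(d)$ with the following property. Let $\ell_0\ge\sqrt n$ and $\ell_1=C_0^d\ell_0$. Let $\vt\in\mathcal T$ satisfy $|\tau|<\ell_0$ and $t_1,t_2\ge\ell_1$. Suppose that $f_1,f_2:Y\to[0,1]$ are $(u,2^{\ell_1})$--smooth and $(v,2^{\ell_1})$--smooth, respectively. Then
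\[
\E f_1f_21_{E_\vt}\ll\sigma_\vt\,\E f_1f_2+2^{-c\ell_0/\log n}\,.
\]
\end{proposition}

We first fix the parameters. By the pigeonhole principle there is $s=C_0^j\ell_0$, $0\le j\le d-2$, such that no $t_i$ lies in $[s,C_0s)$. After reordering the last $d-2$ coordinates, we have $t_i\ge C_0s$ for $i\le e$ and $t_i<s$ for $i>e$, where $2\le e\le d$.

Choose $r=\lceil s/\log n\rceil$ distinct primes $p_1,\dots,p_r\in[n,n^2]$ not dividing $q$, and put
\[
L=p_1\cdots p_r\,,\qquad Q=L^2\,,\qquad Z=L^{C_0/3}\,.
\]
Then $2^s\le L\le n^{2r}\le2^{3s}$. Hence $2^{\ell_1}\ge Z$ and $X_1,\dots,X_e\ge Z$, while $2^{|\tau|}$ and the remaining $X_i$ are at most $L$.

The constant $C_0$ is chosen last, and no other constant in this section depends on it. We call a quantity {\it negligible} if it is $O(L^CZ^{-c})$. A negligible quantity can thus be made smaller than any prescribed power of $1/L$.

\subsection{The space of lattices}

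Put $R=\Z[1/L]$ and $\mathbb A=\R\times\prod_{p\mid L}\mathbb Q_p$, and let $\mathcal O_p$ be the ring of $p$--adic integers. Let $\Gr$ be the group of $d\times d$ block matrices $\left(\begin{smallmatrix}g&w\\0&1\end{smallmatrix}\right)$ with $g\in\SL_e$. Equip $\X=\Gr(\mathbb A)/\Gr(R)$ with its invariant probability measure.

We view the points of $\X$ as the modules $gR^d\subset\mathbb A^d$, $g\in\Gr(\mathbb A)$. The vectors of $x\in\X$ which are integral at all $p\mid L$ project to a lattice $x_\R\subset\R^d$. Let $\sys(x)$ be the length of its shortest nonzero vector.

Let $\mathcal K\subset\prod_{p\mid L}\Gr(\mathcal O_p)$ be the principal congruence subgroup of level $L^2$. Then $\mathcal K\backslash\X$ is a cover of $\Gr(\R)/\Gr(\Z)$ of degree $L^{O(1)}$, and its injectivity radius on $\{\sys\ge\eps\}$ is $\gg\eps^C$. For $D\ge L$ we call a function $\Theta$ on $\X$ {\it $D$--regular} if it is $\mathcal K$--invariant, $|\Theta|\le D$, and
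\[
|\Theta(gx)-\Theta(x)|\le D\|g-1\|\qquad\mbox{for all }g\in\Gr(\R)\,,\ x\in\X\,.
\]
Such a function is at least $|\Theta(x)|/2$ in absolute value on a ball of radius $|\Theta(x)|/2D$ around $x$. Therefore
\begin{equation}\label{f:pointwise}
|\Theta(x)|\ll(D/\eps)^C\|\Theta\|_2^c\qquad\mbox{if }\ \sys(x)\ge\eps\,,\quad0<\eps\le1\,.
\end{equation}

Define $\vartheta$ by $\vartheta^eX_1\cdots X_e=q$, so that $1\le\vartheta\le L^{O(1)}$. Put $\Delta_i=\vartheta X_i$ for $i\le e$ and $\Delta_i=1$ for $i>e$. Let $\Delta$ be the diagonal matrix over $\mathbb A$ with real component $\mathrm{diag}(\Delta_i)$ and $p$--adic components $\mathrm{diag}(q,1,\dots,1)$. On the set $Y'=\{\va:\gcd(a_1,\dots,a_e,q)=1\}$ we have the map
\[
\iota(\va)=\Delta^{-1}(\La(\va)\otimes R)\in\X\,.
\]
Note that $Y\subseteq Y'$ and $|Y'|\le2|Y|$. For $\la\mid L$ put
\[
g_\la=\mathrm{diag}(\la,\la^{-1},1,\dots,1)\in\Gr(R)\subset\Gr(\mathbb A)\,,\qquad D_\la\va=(\la^{-1}a_1,\la a_2,\vb)\,.
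\]
Then $\iota(D_\la\va)=g_\la\iota(\va)$.

For $0<\eps\le1$ we have
\begin{equation}\label{f:tight}
\PP_{Y'}(\sys(\iota(\va))<\eps)\ll L\eps^{1/4}\,,
\end{equation}
and the same holds with any $\Delta_1,\dots,\Delta_e\ge1$ whose product is $q$. To see this, note first that $\sum_{h\mid q}h^{-3/4}\le\exp(O(n^{1/4}))\le L$. Consider the integer vectors with $|x_i|<\eps\Delta_i$ for all $i$. Those with at least two nonzero coordinates and $\gcd(\vx,q)=h$ number $O(\eps^2q/h^2)$, and each lies in $\La(\va)$ with probability $O(h/q)$. Their total contribution is $O(L\eps^2)$. If a vector with only the $i$th coordinate nonzero lies in $\La(\va)$, then $\gcd(a_i,q)>1/\eps$. Since $\E\gcd(a_i,q)^{1/4}\ll L$, Markov's inequality gives \eqref{f:tight}.

When $e=d$, let $\Delta_*$ be $\Delta$ with its real component replaced by the scalar $q^{1/d}$. The Hecke operator $\mathsf H$ is defined by letting $\mathsf H\Theta(x)$ be the mean of $\Theta(\Delta_*^{-1}x')$ over the submodules $x'\subset x$ with $x/x'\simeq\Z_q$. We use the uniform spectral gap for congruence quotients in the following standard forms.

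\begin{theorem}\label{t:gap}
Let $\Theta_1,\Theta_2\in L^2(\X)$ have mean zero. The following bounds are uniform in $L$.

\noindent{\rm(a)} If $p\mid L$ and both functions are $\Gr(\mathcal O_p)$--invariant, then $|\langle\Theta_1\circ g_p,\Theta_2\rangle|\ll p^{-c}\|\Theta_1\|_2\|\Theta_2\|_2$.

\noindent{\rm(b)} If both functions are $D$--regular and $g\in\SL_e(\R)$, then $|\langle\Theta_1\circ g,\Theta_2\rangle|\ll D^2\|g\|^{-c}$.

\noindent{\rm(c)} If $e=d$, then $\|\mathsf H\Theta_1\|_2\ll q^{-c}\|\Theta_1\|_2$.
\end{theorem}

For $e=d$ this is the decay of matrix coefficients on the adelic quotient of $\SL_e$, which holds uniformly on all congruence covers, see \cite{COU}, \cite[Section 3]{GMO}. It rests on the bound of Gelbart and Jacquet for $e=2$ and on that of Oh for $e\ge3$. In (b) one smooths the functions along $\mathrm{SO}_e$, and in (c) one applies the decay to $\mathsf H\mathsf H^*$. For $e<d$, consider the points of $\X$ for which the columns of $w$ are torsion points of distinct prime orders modulo $gR^e$. They form a congruence cover of $\SL_e(\mathbb A)/\SL_e(R)$, and these covers equidistribute in $\X$ as the orders grow. So (a) and (b) pass to the limit for bounded continuous functions, and (a) extends by density.

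The proof of the next lemma combines two familiar devices: Hecke operators, as in \cite{COU}, and the thickening argument of Margulis, as in \cite{KM}.

\begin{lemma}\label{l:equi}
If $\Theta$ is $D$--regular, then $\E_{Y'}\Theta\circ\iota=\int\Theta+O(D^CZ^{-c})$.
\end{lemma}

\begin{proof}
We may assume that $\int\Theta=0$. Split the indices into two nonempty sets $I\subseteq\{1,\dots,e\}$ and $I'$, and suppose that $\Delta_i/\Delta_j\ge T$ on $I\times I'$. Let $\mathcal U$ be the group of matrices $1+w$ with $w$ supported on $I\times I'$. An integer matrix $\gamma\in\mathcal U$ with $\gamma\equiv1\pmod{L^2}$ preserves the distribution of $\La(\va)$. The $p$--adic components of $\Delta^{-1}\gamma\Delta$ lie in $\mathcal K$, and the real components are $O(L^2/T)$--dense in $\mathcal U(\R)$. Hence
\begin{equation}\label{f:invariance}
\E\,\Theta(y\,\iota(\va))=\E\,\Theta(\iota(\va))+O(DL^2/T)\qquad\mbox{for all }y\in\mathcal U(\R)\,.
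\end{equation}
If $e<d$, take $I=\{1,\dots,e\}$ and $T=Z$. The fibres of $\X\to\SL_e(\mathbb A)/\SL_e(R)$ are compact abelian groups in which $\mathcal U(\R)$ is dense. So \eqref{f:invariance} lets us replace $\Theta$ by its mean over the fibres, which is again $D$--regular. Thus we may assume that $e=d$.

Put $T_0=\max\Delta_i/\min\Delta_i$. The mean in question equals $\mathsf H\Theta(x_0)$, where $x_0=\Delta_*\Delta^{-1}R^d$ and $\sys(x_0)\ge1/T_0$. The function $\mathsf H\Theta$ is $D$--regular. By \eqref{f:pointwise} and Theorem \ref{t:gap}(c) the mean is $O((DT_0)^Cq^{-c})$. As $q\ge Z$, this suffices when $T_0$ is at most a small fixed power of $Z$.

Otherwise there is a splitting as above with $T=T_0^{1/d}\ge Z^c$. Let $g_*$ be the real diagonal matrix with entries $Z^{1/|I|}$ on $I$ and $Z^{-1/|I'|}$ on $I'$. Fix a smooth compactly supported probability density $\psi$ on $\mathcal U(\R)$ and put
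\[
\widetilde\Theta(x)=\int\Theta(g_*yx)\psi(y)\,dy\,.
\]
By \eqref{f:invariance} it is enough to estimate $\E\,\widetilde\Theta(g_*^{-1}\iota(\va))$. Conjugation by $g_*$ expands $\mathcal U(\R)$ by a factor of at least $Z^{1/d}$, so Theorem \ref{t:gap}(b) gives $\|\widetilde\Theta\|_2^2\ll D^2Z^{-c}$.

Moreover, $\widetilde\Theta$ is $O(D)$--regular. Indeed, for $g$ close to $1$ write $yg=by'$, where $y'\in\mathcal U(\R)$ and $b$ belongs to the opposite parabolic subgroup. Then $\|g_*bg_*^{-1}-1\|\ll\|g-1\|$, and the map $y\mapsto y'$ is $O(\|g-1\|)$--close to the identity in the $C^1$ norm.

The real entries of $\Delta g_*$ are at least $1$, so \eqref{f:tight} applies to $g_*^{-1}\iota(\va)$. Together with \eqref{f:pointwise} it bounds the mean by $O(DL\eps^{1/4}+(D/\eps)^CZ^{-c})$. It remains to take for $\eps$ a small negative power of $Z$.
\end{proof}

From now on $U,V$ are the operators \eqref{def:UV} on $L^2(Y)$ with $Q=L^2$ and $N=\lfloor Z^{c_1}\rfloor$, where $c_1>0$ is a small constant.

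\begin{corollary}\label{c:mix}
Let $\Theta$ be $L^{O(1)}$--regular. Each of the operators $U,U^*,V,V^*$ maps $\Theta\circ\iota$ to the constant $\int\Theta$, up to an error which is negligible in $L^2(Y)$.
\end{corollary}

\begin{proof}
Assume again that $\int\Theta=0$. By $\mathcal K$--invariance, $\Theta(\iota(u^{Qj}\va))=\Theta(y^j\iota(\va))$. Here $y$ is a real elementary matrix whose off--diagonal entry has absolute value $Q2^{\pm\tau}\in[1,L^3]$. The function $(N^{-1}\sum_{j=1}^N\Theta\circ y^{\pm j})^2$ is $(LN)^{O(1)}$--regular, and its integral is $O(L^CN^{-c})$ by Theorem \ref{t:gap}(b). We apply Lemma \ref{l:equi} to it and restrict from $Y'$ to $Y$ by positivity. The same argument works for $v$.
\end{proof}

\subsection{Proof of Proposition \ref{p:tri}}

Let $\chi:\R\to[0,1]$ be a $1$--Lipschitz function equal to $1$ on $[-2,2]$ and to $0$ outside $[-3,3]$. Put
\[
\Phi(x)=\max_{0\ne\mathbf y\in x_\R}\ \prod_{i=1}^d\chi(y_i\Delta_i/X_i)\,.
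\]
Then $\Phi\circ\iota\ge1_{E_\vt}$. For each integer choice of $y_{e+1},\dots,y_d$, the mean number of nonzero $\mathbf y\in x_\R$ with $|y_1|,\dots,|y_e|\le3/\vartheta$ equals $(6/\vartheta)^e$. For the zero choice this is Siegel's mean value theorem, and for the others it follows from translation invariance. Hence $\int\Phi\ll\vartheta^{-e}X_{e+1}\cdots X_d=\sigma_\vt$.

Put $\phi=\Phi-\int\Phi$ and $\phi_\la=\phi\circ g_\la$. The functions $\phi_\la$, $\la\mid L$, are $L^{O(1)}$--regular and bounded by $1$. We have to estimate
\[
\delta=\E_Y\,f_1f_2\cdot(\phi\circ\iota)\,.
\]

{\sf Step 1 -- the tensor power.} Let $m=O(\log n)$ be an even integer, to be chosen in Step 3. Let $\Omega$ be the set of $m$--tuples $\omega=(\la_1,\dots,\la_m)$ of divisors of $L$, and let $\mathcal H$ be the real space $L^2(\Omega)$. Define $F_1,F_2:Y\to\mathcal H$ and $\Psi:\X\to\mathcal H$ by
\[
F_j(\va)(\omega)=\prod_{i=1}^mf_j(D_{\la_i}\va)\,,\qquad\Psi(x)(\omega)=\prod_{i=1}^m\phi_{\la_i}(x)\,.
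\]
We write $\Psi(\va)$ for $\Psi(\iota(\va))$, and we multiply elements of $\mathcal H$ pointwise. Each $D_\la$ permutes $Y$. Averaging over $\la$ and using H\"older's inequality, we obtain
\begin{equation}\label{f:tensor}
\delta^m\le\E_Y\Big(\E_{\la\mid L}\,f_1(D_\la\va)f_2(D_\la\va)\phi_\la(\iota(\va))\Big)^m=\E_Y\langle F_1,\Psi F_2\rangle\,.
\end{equation}
We have $D_\la u^Q=u^{Q/\la^2}D_\la$ and $D_\la v^Q=v^{Q\la^2}D_\la$. Thus $F_1$ is $(u^Q,Z/L^5)$--smooth and $F_2$ is $(v^Q,Z/L^5)$--smooth. Any function of $(F_j,\vb)$ has the same smoothness as $F_j$, so the errors in \eqref{f:smooth} are negligible for all the functions below.

There is a set $\mathcal N\subset\X$ of size $L^{O(1)}$ such that for every $x$ with $\sys(x)\ge L^{-8}$ some $z\in\mathcal N$ satisfies $|\phi_\la(x)-\phi_\la(z)|\le1/L$ for all $\la\mid L$. One takes a sufficiently fine net in the corresponding part of $\mathcal K\backslash\X$. It is essential that $\mathcal N$ does not depend on $m$. Put
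\[
h_0=(|\mathcal N|L^2)^{1/\kappa}=L^{O(1)}\,,\qquad\eta=h_0^{-5}\,.
\]
For large $C_0$ we have $h_0\le N$.

For each $\vb$ the operator $\xi\mapsto\E_{Y_2}\langle\xi,F_1\rangle F_1$ on $\mathcal H$ is nonnegative and has trace at most $1$. Let $\psi_i=\psi_{i,\vb}$ be its orthonormal eigenvectors with eigenvalues greater than $\eta$. There are at most $1/\eta$ of them, and the eigenvalue equation gives $\|\psi_i\|_\infty\le1/\eta$. Write
\[
F_1=F'+F''\,,\qquad F'=\sum_i\langle F_1,\psi_i\rangle\psi_i\,.
\]

{\sf Step 2 -- the small eigenvalues.} By \eqref{f:tight} and the choice of $\mathcal N$,
\begin{equation}\label{f:net}
\E_Y|\langle F'',\Psi F_2\rangle|\ll\frac mL+\Big(\sum_{z\in\mathcal N}\E_Y\langle F'',\Psi(z)F_2\rangle^2\Big)^{1/2}.
\end{equation}
Fix $z$ and $\vb$. Let $G_1$ and $G_2$ be the tensor squares of $F''$ and of $\Psi(z)F_2$. Then
\[
\langle G_1(\va),G_2(\va')\rangle=\langle F''(\va),\Psi(z)F_2(\va')\rangle^2\ge0\,.
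\]
By the definition of $F''$, the mean of this expression over {\it independent} $\va,\va'\in Y_2\times\{\vb\}$ is at most $\eta$.

Let $\Pi$ project $L^2(Y_2)$ onto the sum of all irreducible subspaces of level at most $h_0$. Since the action on $Y_2$ is transitive, $\Pi$ has rank at most $\sum_{h\le h_0}|\SL_2(\Z_h)|\le h_0^4$, and its integral kernel is bounded by its rank. Hence $|\E\langle\Pi G_1,G_2\rangle|\le h_0^4\eta$. Further, up to a negligible error,
\[
\E\langle(1-\Pi)G_1,G_2\rangle=\E\langle(1-\Pi)G_1,UVG_2\rangle\ll h_0^{-\kappa}
\]
by \eqref{f:smooth} and Lemma \ref{l:exp}, which applies because $Q\le h_0^\kappa$. So each term of the sum in \eqref{f:net} is $O(h_0^{-\kappa})$, and
\begin{equation}\label{f:high}
\E_Y|\langle F'',\Psi F_2\rangle|\ll m/L\,.
\end{equation}

{\sf Step 3 -- the large eigenvalues.} Regard $\Psi$ as a multiplication operator on $L^2(Y;\mathcal H)$ and put $\mathsf T=V\Psi U$. By \eqref{f:smooth}, the quantity $|\E_Y\langle F',\Psi F_2\rangle|$ is at most $\|\mathsf TF'\|_2$ plus a negligible error. Let $k=O(1)$ be an integer, to be chosen below. Since $\|F'\|_2\le1$, the spectral theorem gives
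\[
\|\mathsf TF'\|_2^{2k}\le\langle F',(\mathsf T^*\mathsf T)^kF'\rangle=\E\langle F'(\va^{(0)}),\Xi F'(\va^{(2k+1)})\rangle\,,\qquad\Xi=\prod_{j=1}^{2k}\Psi(\va^{(j)})\,.
\]
Here $\va^{(0)}$ is uniform on $Y$, and $(\va^{(j)})$ is the Markov chain with transition operators $U^*,V^*V,UU^*,\dots,V^*V,U$. The coordinate $\vb$ is constant along the chain.

The last inner product is at most $\sum_{i,i'}|\langle\psi_i\psi_{i'},\Xi\rangle|$. We apply the Cauchy--Schwarz inequality for fixed $\vb$, expand the square, and then average over $\vb$. This gives
\begin{equation}\label{f:path}
\|\mathsf TF'\|_2^{2k}\le\eta^{-4}\Big(\E_{\omega,\omega'}\,\E_\vb\,\big|\E\big(\Xi(\omega)\Xi(\omega')\mid\vb\big)\big|\Big)^{1/2}.
\end{equation}
The function $\Theta(x)=\Psi(x)(\omega)\Psi(x)(\omega')$ is $L^{O(1)}$--regular and bounded by $1$, and $\Xi(\omega)\Xi(\omega')=\prod_j\Theta(\iota(\va^{(j)}))$. Apply Corollary \ref{c:mix} $2k$ times, starting from the end of the chain. We find that the conditional expectation of this product given $\va^{(0)}$ is $(\int\Theta)^{2k}$, up to a negligible error in $L^2(Y)$. So, up to a negligible error, the expression in the outer brackets in \eqref{f:path} equals
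\begin{equation}\label{f:moment}
\E_{\omega,\omega'}\Big(\int\Theta\Big)^{2k}=\int_{\X^{2k}}\Big(\E_{\la\mid L}\prod_{j=1}^{2k}\phi_\la(x_j)\Big)^{2m}.
\end{equation}

Since $1/\eta=L^{O(1)}\le n^{O(r)}$, we can choose an even $m\asymp\log n$ with $(4/5)^{2mr}\le\eta^{10}$. Next we choose the constant $k$ so large that Theorem \ref{t:LD} of the appendix applies with $2k$ and $2m$. This is possible because $r\ge\sqrt n/\log n$. Then \eqref{f:moment} is at most $\eta^{10}$. Finally we take $C_0$ large, and \eqref{f:path} gives $\|\mathsf TF'\|_2^{2k}\ll\eta\le1/L$.

Combining this with \eqref{f:tensor} and \eqref{f:high}, we get $\delta^m\ll L^{-1/(2k)}$. As $L\ge2^{\ell_0}$ and $m\ll\log n$, it follows that $|\delta|\ll2^{-c\ell_0/\log n}$. Proposition \ref{p:tri} is proved. $\hfill\Box$

\section{Completion of the proof and discussion}\label{s:end}

We begin with a classical criterion, see \cite{Kor} or \cite[Lemma 2]{MMS}, and a first moment estimate.

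\begin{lemma}\label{l:crit}
Let $a\in\Z_q^*$. If $|xy|\ge q/M$ for all nonzero integers $x,y$ with $ax\equiv y\pmod q$, then $\mathcal M(a)\le M$.
\end{lemma}

\begin{lemma}\label{l:first}
Let $1\le s<d$, $X_1,\dots,X_s\ge1$ and $y\in\Z_q$. For a uniform $\vb\in(\Z_q^*)^s$, the mean number of nonzero $\vx\in\Z^s$ with $|x_i|\le X_i$ and $\vb\cdot\vx\equiv y\pmod q$ is $O((\log n)^dX_1\cdots X_s/q)$.
\end{lemma}

\begin{proof}
If $x_i$ is the only nonzero coordinate, then $\gcd(x_i,q)$ must equal $h=\gcd(y,q)$. There are at most $2X_i/h$ such values, and each is a solution with probability $1/\varphi(q/h)\le h/\varphi(q)$. For each $h\mid q$ there are $O(X_1\cdots X_s/h^2)$ vectors with at least two nonzero coordinates and $\gcd(\vx,q)=h$. Each is a solution with probability at most $(q/\varphi(q))^sh/q$. Finally, $\sum_{h\mid q}1/h\le q/\varphi(q)$.
\end{proof}

Take a large integer constant $C_1$ and put
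\[
\ell_0=\lceil C_1K\log n\rceil\,,\qquad\ell_1=C_0^d\ell_0\,,\qquad\ell=C_1\ell_1\,,\qquad M_d=Mn^{d-2}\,.
\]
The constant in the definition of $M$ is chosen last, so that $\ell/M$ is as small a constant as we need. The lower bound on $K$ gives $\ell_0\ge\sqrt n$ and $n/\ell\le K$. For $\vt\in\mathcal T$ define the weight
\begin{equation}\label{def:w}
w_\vt=(M_d\sigma_\vt)^{-\alpha}\,1[M_d\sigma_\vt\ge4^{-d}]+1[t_i=0\mbox{ for all }i\ge3\,,\ 4^{-d}\le M\sigma_\vt\le1]\,.
\end{equation}
There are $O(n^{d-2})$ vectors $\vt$ with given $\sigma_\vt$ and $\tau(\vt)$. Summing a geometric series, we get for every integer $j$
\begin{equation}\label{f:level}
\sum_{\tau(\vt)=j}w_\vt\sigma_\vt\ll1/M\,.
\end{equation}

\subsection{The two halves}

Fix $\vb\in(\Z_q^*)^{d-2}$ and identify $\theta\in\{0,\dots,q-1\}$ with the point $(\theta,1,\vb)\in Y$. For an integer $j\ge0$ let $\mathcal P_j$ be the partition of this line according to the value of $\lfloor2^{\lfloor n\rfloor-j}\theta/q\rfloor$. These partitions are nested. For $j\le\lfloor n\rfloor$ the cells are intervals of between $2^j$ and $2^{j+1}$ points, and for $j\ge\lfloor n\rfloor$ there is a single cell.

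For $\tau(\vt)\ge0$ let $E_\vt^*$ be the union of the cells of $\mathcal P_{\tau(\vt)}$ which meet $E_\vt$. For $j\ge1$ put
\[
W_j=W_j(\vb)=\Big\{\theta:\ \sum_{i\ell\le\tau(\vt)<(i+1)\ell}w_\vt1_{E_\vt^*}(\theta)<1\ \mbox{ for all }i\ge j\Big\}\,.
\]
This set is a union of cells of $\mathcal P_{j\ell}$. We estimate its size by the inductive method of Peres and Schlag \cite{PS}.

\begin{lemma}\label{l:half}
All but a proportion $o(1)$ of the vectors $\vb\in(\Z_q^*)^{d-2}$ have the following properties, in which $\PP$ refers to $\theta$.

\noindent{\rm(a)} The $(d-1)$--dimensional vector $(1,\vb)$ satisfies $P_\alpha(1,\vb)<(M_d/q)^\alpha$.

\noindent{\rm(b)} $\PP(W_1)\ge2^{-n/\ell}$.

\noindent{\rm(c)} $\PP(W_1\cap E_\vt^*)\ll\sigma_\vt\PP(W_1)$ for all $\vt\in\mathcal T$ with $0\le\tau(\vt)<\ell$.
\end{lemma}

We call such $\vb$ {\it good}. For $d=2$ the lemma says that the empty vector is good.

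\begin{proof}
The lattice $\La(1,\vb)$ is distributed as the lattice of a uniform vector from $(\Z_q^*)^{d-1}$. Lemma \ref{l:first}, applied to dyadic boxes, gives
\[
\E_\vb\sum_{0\ne\vx\in\La(1,\vb)}\min\Big\{1,\Big(\frac q{M_dH(\vx)}\Big)^\alpha\Big\}\ll\frac{(\log n)^dn^{d-2}}{M_d}=o(1)\,.
\]
Property (a) holds whenever this sum is less than $1$.

Next we show that for almost all $\vb$, for every $\vt\in\mathcal T$ with $\tau\ge0$, and for every union $W$ of cells of $\mathcal P_{\tau+\ell}$,
\begin{equation}\label{f:local}
\PP(W\cap E_\vt^*)\le C\sigma_\vt\PP(W)+2^{-\ell/2}\,.
\end{equation}
Let $J$ be a cell of $\mathcal P_{\tau+\ell}$, let $J_*\le2|J|$ be the largest size of such a cell, and fix $\theta_0\in J$. Suppose that $\theta\in J\cap E_\vt$, with a vector $\vx$ as in \eqref{def:E}. Then
\[
\mathbf y=(x_1,\,x_2+(\theta-\theta_0)x_1,\,x_3,\dots,x_d)\in\La(\theta_0,1,\vb)\,.
\]
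This vector satisfies $|y_i|\le X_i'$, where $X_2'=4X_1J_*$ and $X_i'=2X_i$ for $i\ne2$. It determines $\theta$ up to $O(2^\tau)$, so it accounts for $O(1)$ cells of $\mathcal P_\tau$.

Call $\theta_0$ {\it exceptional} for $\vt$ if some nonzero $\xi\in\Z_q$ satisfies $\|\xi a_i/q\|\le1/X_i'$ for all $i$. Here $\va=(\theta_0,1,\vb)$ and $\|\cdot\|$ is the distance to the nearest integer. To count the vectors $\mathbf y$, majorize $1_{[-1,1]}$ by a nonnegative function whose Fourier transform is supported in $[-1/2,1/2]$, and apply Poisson summation. If $\theta_0$ is not exceptional, only $\xi=0$ contributes, and there are $O(X_1'\cdots X_d'/q)=O(2^{-\tau}\sigma_\vt|J|)$ vectors. Thus $|J\cap E_\vt^*|\ll\sigma_\vt|J|$ unless all points of $J$ are exceptional.

There are at most $2q/X_2'$ nonzero $\xi$ with $\|\xi/q\|\le1/X_2'$. There are none if $J$ is the whole line, and otherwise $|J|\ge2^{\tau+\ell}$. Each such $\xi$ has additive order $h\ge X_2'\ge X_1'$, so the condition with $i=1$ holds for a proportion at most $3/X_1'$ of all $\theta_0$. For $i\ge3$ the condition has probability at most $2h/(\varphi(h)X_i')\ll(\log n)/X_i'$. Hence a random pair $(\theta_0,\vb)$ is exceptional with probability $O((\log n)^d2^{-\ell}/\sigma_\vt)$. Summing over $\vt$ and using Markov's inequality, we obtain \eqref{f:local} for almost all $\vb$.

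For such $\vb$, bounds \eqref{f:local} and \eqref{f:level} give
\[
\PP(W_{j+1}\setminus W_j)\le\sum_{j\ell\le\tau(\vt)<(j+1)\ell}w_\vt\,\PP(W_{j+2}\cap E_\vt^*)\le\tfrac1{10}\PP(W_{j+2})+2^{-\ell/3}\,,
\]
because $\ell/M$ is small. For $j>n/\ell$ the set $W_j$ is the whole line, and $2^{-\ell/3}=o(2^{-n/\ell})$. Downward induction now shows that $\PP(W_j)\ge\frac12\PP(W_{j+1})$ for all $j\ge1$. This proves (b). Property (c) follows from \eqref{f:local} with $W=W_2\supseteq W_1$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

Define a function on $Y$ by
\[
f_1(\va)=\frac{1[a_1a_2^{-1}\in W_1(a_2^{-1}\vb)]}{\PP(W_1(a_2^{-1}\vb))}\qquad\mbox{if }a_2\in B\mbox{ and }a_2^{-1}\vb\mbox{ is good}\,,
\]
and $f_1(\va)=0$ otherwise. Define $f_2$ in the same way, with the first two coordinates exchanged and with $A$ in place of $B$. These functions are bounded by $2^{n/\ell}\le2^K$, and they are $(u,2^\ell)$--smooth and $(v,2^\ell)$--smooth, respectively.

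The product $\bar f_1\bar f_2$ of their orbit averages is the indicator of the set where $a_1\in A$, $a_2\in B$, and both $a_1^{-1}\vb$ and $a_2^{-1}\vb$ are good. Therefore
\[
\mathfrak m:=\E\bar f_1\bar f_2=(1-o(1))\,|A||B|\varphi(q)^{d-2}/|Y|\ge2^{-3K}\,.
\]
By Corollary \ref{c:bi} we have $\E f_1f_2=(1+o(1))\mathfrak m$. We claim that
\begin{equation}\label{f:strip}
\sum_{|\tau(\vt)|<\ell}w_\vt\,\E f_1f_21_{E_\vt}\le\big(O(\ell/M)+o(1)\big)\mathfrak m\,.
\end{equation}
The sum has $n^{O(1)}$ terms and bounded weights, so an error of $O(2^{-4K})$ in each term is acceptable.

\medskip
{\sf Case (i): $\ell_0\le|\tau|<\ell$.} By symmetry assume that $\tau>0$. Multiply $f_1$ by the indicator of the condition $a_1a_2^{-1}\in E_\vt^*$, where $E_\vt^*$ is taken on the line corresponding to $a_2^{-1}\vb$. The product majorizes $f_11_{E_\vt}$ and is $(u,2^{\ell_0})$--smooth. By Lemma \ref{l:half}(c) its orbit average is $O(\sigma_\vt\bar f_1)$. So Corollary \ref{c:bi} gives
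\begin{equation}\label{f:one}
\E f_1f_21_{E_\vt}\ll\sigma_\vt\mathfrak m+2^{-4K}\,.
\end{equation}

{\sf Case (ii): $|\tau|<\ell_0$ and $t_1,t_2\ge\ell_1$.} Apply Proposition \ref{p:tri} to $2^{-K}f_1$ and $2^{-K}f_2$. For large $C_1$ we get \eqref{f:one} again. By \eqref{f:level}, the first two cases contribute an acceptable amount to \eqref{f:strip}.

\medskip
{\sf Case (iii): $|\tau|<\ell_0$ and $\min\{t_1,t_2\}<\ell_1$.} Here $t_1,t_2\le2\ell_1=o(n)$. So $d\ge3$, and the second term in \eqref{def:w} vanishes. We majorize $1_{E_\vt}(\va)$ by
\[
\chi_\vt(\va)=2^d\sum_{\vx}\ \prod_{i\ge3}\Big(1-\frac{|x_i|}{4X_i}\Big)_+=\sum_{x_1,x_2}\ \sum_{\xi\in\Z_q}\gamma_\vb(\xi)\exp\Big(\frac{2\pi i\,\xi(x_1a_1+x_2a_2)}q\Big)\,.
\]
The first sum is over $\vx\in\La(\va)$, and in both sums $x_1,x_2$ are restricted as in \eqref{def:E}. The coefficients $\gamma_\vb(\xi)$ are nonnegative, being multiples of products of Fej\'er kernels. Their sum over $\xi$ is at most $2^d$ times the number of points of $\La(\vb)$ with $|x_i|\le4X_i$, $i\ge3$. By Lemma \ref{l:first} this number has mean $O(n)$ over $\vb\in(\Z_q^*)^{d-2}$.

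A character of $a_2$ is $u$--invariant and a character of $a_1$ is $v$--invariant. Thus we can apply Corollary \ref{c:bi} term by term for each $\vb$. It gives
\[
\E f_1f_2\chi_\vt=\E\bar f_1\bar f_2\chi_\vt+O(n2^{2K+4\ell_1-c\ell})\,,
\]
and the error is $O(2^{-4K})$ for large $C_1$. In the main term the vectors with $x_3=\dots=x_d=0$ contribute $2^{O(\ell_1)}/q\ll2^{-4K}$. For the other vectors we fix $a_1\in A$, $a_2\in B$, $x_1$, $x_2$ and apply Lemma \ref{l:first}. They contribute $O((\log n)^d\sigma_\vt\mathfrak m)$. The sum of $w_\vt\sigma_\vt$ over the present case is $O(\ell_1^2n^{d-3}/M_d)=O(M/n)$. Since $K\le n^{0.99}$, this case contributes $o(\mathfrak m)$ in all, and \eqref{f:strip} is proved.

\medskip
It follows that
\[
\E\,f_1f_2\Big(1-\sum_{|\tau(\vt)|<\ell}w_\vt1_{E_\vt}\Big)\ge\mathfrak m/2\,.
\]
So the function under the expectation is positive at no fewer than $2^{-2n/\ell-1}\mathfrak m|Y|$ points. They lie in $A\times B\times(\Z_q^*)^{d-2}$ and make up a proportion at least $2^{-2n/\ell-2}\ge q^{-1/(K\log n)}$ of this set.

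Let $\va$ be one of these points. We have split $\mathcal T$ into $O(n/\ell)$ groups, and on each group the sum of $w_\vt1_{E_\vt}(\va)$ is less than $1$. Hence
\begin{equation}\label{f:final}
\va\notin E_\vt\ \mbox{ whenever }w_\vt\ge1\,,\qquad\sum_{\vt\in\mathcal T}w_\vt1_{E_\vt}(\va)\ll n/M\,.
\end{equation}

Suppose that $0\ne\vx\in\La(\va)$ and $H(\vx)<q/M_d$. Then $x_1x_2\ne0$ by Lemma \ref{l:half}(a). Doubling $\vx$ several times, we may assume that $2^{-d}q/M_d\le H(\vx)<q/M_d$. Define $\vt$ by $2^{t_i}\le\max\{1,|x_i|\}<2^{t_i+1}$. Then $\va\in E_\vt$ and $4^{-d}\le M_d\sigma_\vt<1$, which contradicts \eqref{f:final}. So $\rho(\va)\ge q/M_d$. In the same way, the second term in \eqref{def:w} excludes the vectors $(x_1,x_2,0,\dots,0)$ with $0<|x_1x_2|<q/M$. By Lemma \ref{l:crit} we obtain \eqref{f:main}.

To prove \eqref{f:main_P}, write $|\mathbf s|=\sum s_i$ and $\mathcal B_{\mathbf s}=\{\vx:|x_i|<2^{s_i+1}\mbox{ for all }i\}$ for $\mathbf s\in\Z_{\ge0}^d$. Call $\vt$ {\it minimal} if it is coordinatewise minimal among the indices for which $\mathcal B_\vt$ contains a nonzero $\vx\in\La(\va)$. In this case $2^{t_i}\le\max\{1,|x_i|\}$ for all $i$. Also $\sigma_\vt\le1$ by the pigeonhole principle, and $M_d\sigma_\vt\ge2^{-d}$ by \eqref{f:main}.

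If $\mathcal B_{\mathbf s}$ contains a nonzero lattice point, then $\mathbf s\ge\vt$ for some minimal $\vt$. A half--open box with sides $2^{t_i}$ contains at most one lattice point, so $\mathcal B_{\mathbf s}$ contains $O(2^{|\mathbf s|-|\vt|})$ of them. Therefore
\[
P_\alpha(\va)\ll\sum_{\vt\ \mathrm{minimal}}\ \sum_{\mathbf s\ge\vt}2^{(1-\alpha)|\mathbf s|-|\vt|}\ll\sum_{\vt\ \mathrm{minimal}}2^{-\alpha|\vt|}\ll\frac nM\Big(\frac{M_d}q\Big)^\alpha.
\]
In the last step we used Lemma \ref{l:half}(a) when $x_1x_2=0$, and \eqref{f:final} otherwise. This is \eqref{f:main_P}. Taking the least admissible $K$ gives \eqref{f:index}. $\hfill\Box$

\bigskip
\noindent{\it Proof of Corollary \ref{c:main}.} We use Theorem \ref{t:main} with $d=2$. For (a), let $A$ be the coset and $B$ the subgroup.

For (b), put $K=2\sqrt{sn/\log n}$ and join two residues $a,a'$ if $\rho(a,a')\ge q/M$. This relation is symmetric and has no loops. By Lemma \ref{l:crit}, both ratios of two joined residues have partial quotients at most $M$. By Theorem \ref{t:main}, any set of density at least $2^{-K}$ has an element joined to a proportion at least $2^{-K/(4s)}$ of the set. We choose such an element, pass to its neighbours, and repeat. The initial density is at least $2^{-K/2}$, so we can make $s$ steps. $\hfill\Box$

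\bigskip
Let us indicate where the method stops. Each half has density about $2^{-n/M}$, and the saving from a strip of width $\ell$ cannot be better than $2^{-O(\ell)}$. So we need $\ell\gg n/M$. On the other hand, the union bound \eqref{f:strip} requires $\ell\ll M$. Thus the argument cannot pass $M=\sqrt{\log q}$, a threshold which for $d=2$ was pointed out in \cite{Sh}. The additional factor $\sqrt{\log\log q}$ appears because $L$ has only $L^{O(1/\log\log q)}$ divisors.

\bigskip
{\bf Question.} Does \eqref{f:main} hold with a constant $M$ for every large $q$ and all sets $A,B$ of size at least $q^{1-c}$?

\section{Appendix}

Here we prove the large deviation estimate used in \eqref{f:moment}. We keep the notation of Section \ref{s:tri}. All $p_j$ are at least $n$, so the factor in Theorem \ref{t:gap}(a) is at most $\eps:=n^{-c_2}\le1/8$ for some $c_2=c_2(d)>0$. The proof uses the idea that a tensor power of a mixing operator contracts strongly any function that is rarely large along each single coordinate. This idea is familiar from global hypercontractivity \cite{KLLM}.

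\begin{theorem}\label{t:LD}
Let $\phi:\X\to[-1,1]$ have mean zero and be $\Gr(\mathcal O_p)$--invariant for all $p\mid L$. Let $k$ and $m\ge12$ be positive integers with $\eps^k\le3^{-m}$ and $r\ge C(k+m)$, where $C$ is a large absolute constant. Then
\[
\Big\|\,\E_{\la\mid L}\prod_{i=1}^k\phi(g_\la x_i)\Big\|_{L^m(\X^k)}\le(4/5)^r\,.
\]
\end{theorem}

\begin{proof}
Let $S_j$ be the same average taken over $\la\mid p_1\cdots p_j$, and put $p=p_{j+1}$. The function $S_j$ is $\Gr(\mathcal O_p)$--invariant in each variable, and
\[
S_{j+1}=\tfrac12(S_j+S_j\circ g_p)\,,
\]
where $g_p$ acts on all the variables at once.

By Theorem \ref{t:gap}(a) and induction on $j$, any coefficients $|c_\la|\le1$ satisfy
\[
\Big\|2^{-j}\sum_{\la\mid p_1\cdots p_j}c_\la\,\phi\circ g_\la\Big\|_2^2\le\Big(\frac{1+\eps}2\Big)^j\le(3/4)^{2j}\,.
\]
Let $\E_i$ denote integration in $x_i$ alone. The last bound shows that $\E_iS_j^2\le(3/4)^{2j}$ for all values of the other variables.

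Put $G=|S_j|^{m/2}$ and $\zeta=k3^m(3/4)^j$. By Chebyshev's inequality, $\E_i1[|S_j|>\zeta]\le k^{-2}9^{-m}$. So the Cauchy--Schwarz inequality gives
\begin{equation}\label{f:slice}
\|\E_iG\|_2^2\le2\zeta^m+2k^{-2}9^{-m}\|G\|_2^2\,.
\end{equation}
Decompose $G$ orthogonally into $2^k$ components, each of which is, in every variable, either constant or of mean zero. Composition with $g_p$ respects this decomposition. On the component which has mean zero in all the variables, Theorem \ref{t:gap}(a) gains a factor $\eps$ in each variable. Every other component is a component of some $\E_iG$. Using \eqref{f:slice}, we obtain
\[
\langle G\circ g_p,G\rangle\le\eps^k\|G\|_2^2+\sum_{i=1}^k\|\E_iG\|_2^2\le2\cdot3^{-m}\|S_j\|_m^m+2k\zeta^m\,.
\]

For real $a,b$ one has
\[
|(a+b)/2|^m\le(2/3)^m(|a|^m+|b|^m)+3^{m/2}|ab|^{m/2}\,.
\]
Indeed, the first term suffices if one of $|a|,|b|$ is at least three times the other, and the second term suffices otherwise. Consequently
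\[
\|S_{j+1}\|_m^m\le4(2/3)^m\|S_j\|_m^m+2k3^{m/2}\zeta^m\,.
\]
Since $4(2/3)^m\le(3/4)^m$ for $m\ge12$, we get
\[
\|S_{j+1}\|_m\le\tfrac34\|S_j\|_m+4k^23^m(3/4)^j\,.
\]
Starting from $\|S_0\|_m\le1$, we arrive at $\|S_r\|_m\le(1+6rk^23^m)(3/4)^r$. This is at most $(4/5)^r$ when $r\ge C(k+m)$.
\end{proof}

\end{document}
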